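\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic,enumitem}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\bv}[1]{\mathbf{#1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Fit}{\textnormal{\textsc{Fit}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{fullmain}{Theorem 1 (Full Statement)}

\title{Row Reweighting for Learning Noisy Halfspaces\\ from a Nearly Linear Number of Examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Learning a halfspace from noisy labels is one of the oldest problems in learning theory. Suppose that examples come from an arbitrary distribution in $d$ dimensions and that each label is flipped with probability at most $\eta<1/2$ (Massart noise). A sample of size linear in $d$ contains enough information to reach error $\eta+\eps$. Known polynomial time algorithms, however, use a larger polynomial in $d$ unless the data has a margin or a special distribution.

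We close this gap. Our algorithm runs in polynomial time and uses $\tilde O(d/\eps^2)$ examples, with no assumption on the distribution and no dependence on margin or bit length in the sample size. The dependence on $d$ is optimal up to logarithmic factors, and so is the dependence on $\eps$ in the worst case over $\eta$. For random classification noise, the same bound gives error within $\eps$ of the best possible.

The proof rests on the fact that any matrix can be made incoherent by reweighting a few of its rows. The projection matrix of the reweighted sample supplies update directions that each place little weight on most labels. As a result, one small sample can be reused through all rounds of the algorithm.
\end{abstract}

\section{Introduction}\label{sec:intro}

A halfspace is a function $f(\bv x)=\sign(\ip{\bv w}{\bv x}+\theta)$ on $\R^d$. Without noise, linear programming learns one from a number of examples that is linear in $d$. With noise, the basic models are \emph{random classification noise}, where every label is flipped with probability $\eta$, and \emph{Massart noise}, where the flip probability may depend on $\bv x$ but is at most $\eta$. In both models, error $\eta+\eps$ can be reached in polynomial time for every distribution on $\bv x$ \cite{BFKV,Cohen,DGT}.

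These algorithms need many more examples than their noiseless counterpart. For data in the unit ball with margin $\gamma$, efficient algorithms now use only $\tilde O(1/(\gamma^2\eps^2))$ examples \cite{DZ,CKST}. Diakonikolas and Zarifis \cite{DZ} asked for an efficient learner with nearly optimal sample size for general halfspaces, and singled out the dependence on $d$ as the obstacle.

The difficulty is that general data lives at many scales. One can rescale a sample so that some points have a large margin, but these may be only a $1/d$ fraction of it. After they are classified, the rest must be rescaled again. This suggests the following procedure.

\begin{enumerate}[leftmargin=1.8cm,label=\bfseries Step \arabic*]
\item Reweight the unclassified points so that none has a large leverage score.
\item Use the labels to choose a direction in the reweighted data.
\item Update the predictions, and set aside the points that are now classified.
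\item Return to \textbf{Step 1}.
\end{enumerate}

There can be $d$ rounds, so drawing a new sample for each one costs at least $d^2$ examples. Reusing a single sample of size $N$ is delicate. A round may rely on only $N/d$ labels, and the earlier rounds have had about $d$ opportunities to bias exactly those labels. A union bound again asks for $N\ge d^2$.

We show that a suitable version of the procedure works with one sample of nearly linear size.

\begin{theorem}[Learning Halfspaces with Massart Noise]\label{thm:main}
There is a polynomial time algorithm that learns halfspaces in $d$ dimensions, under any distribution and Massart noise of rate at most $\eta$, to error $\eta+\eps$ with probability $1-\delta$, using
\[
O\!\left(\frac{d}{\eps^2}\log^3\frac{d}{\eps\delta}\right)
\]
examples.
\end{theorem}

To our knowledge, no bound that is nearly linear in $d$ was known, even for random classification noise with constant $\eta$ and $\eps$. When $\eta=1/2-2\eps$, every algorithm needs $\Omega(d/\eps^2)$ examples, regardless of running time. As in \cite{BFKV,DGT,DKT}, our hypothesis can be evaluated in polynomial time but is not itself a halfspace.

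\subsection{Our Approach}

We use two ideas from the work of Cohen, Lee, Musco, Musco, Peng, and Sidford on uniform row sampling \cite{CLMMPS}. The first is their coherence reducing reweighting: for any matrix with $d$ columns, lowering the weights of $O(dK)$ rows makes every leverage score at most $1/K$. We apply it to the unlabeled sample, with $K$ roughly $N/d$.

Let $\bv\Pi$ be the projection onto the column span of the reweighted matrix. The columns of $K\bv\Pi$ are our update directions. Incoherence makes them small: their entries are at most $1$ and their squared norms are at most $K$. They are also expressive. The reweighted margins of the unknown halfspace form a vector that $\bv\Pi$ fixes. Once scaled to have $\ell_1$ norm $K$, this vector is a convex combination of the columns of $\pm K\bv\Pi$. So some direction correlates well with the labels, however badly conditioned the data is.

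We choose directions at random, favoring those with high scores. The influence of label $i$ on a choice $\bv h$ is then governed by $h_i^2$, and these quantities sum to at most $K$. With multiplicative updates, $\tilde O(d)$ steps classify a constant fraction of the sample. A typical label therefore accumulates $\sum h_i^2=\tilde O(dK/N)=\tilde O(1)$ over the \emph{entire} run, and we stop using any label that accumulates much more. Consequently, no label has much effect on the run, and the noise still looks random in every step.

It remains to classify new points. The reweightings depend on the whole sample, so we do not try to prove uniform convergence for them. Here we use the second idea from \cite{CLMMPS}: to evaluate a new row, add it to the sample, and argue by symmetry that it behaves like an average row. We add the test point with a blank label and rerun the procedure. Since a single label hardly matters, the test error is close to the training error.

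\subsection{Road Map}
\begin{description}
\item[Section \ref{sec:background}] Discuss earlier algorithms and the sources of our tools.
\item[Section \ref{sec:prelim}] Define the model and fix notation and parameters.
\item[Section \ref{sec:directions}] Obtain update directions from a reweighting (Lemma \ref{lem:directions}).
\item[Section \ref{sec:fit}] Use them to classify a constant fraction of a fixed sample.
\item[Section \ref{sec:reuse}] Show that the labels can be reused in every step (Theorem \ref{thm:success}).
\item[Section \ref{sec:generalize}] Pass from the sample to the distribution (Theorem \ref{thm:partial}).
\item[Section \ref{sec:algo}] Assemble the learner, prove Theorem \ref{thm:main}, and discuss optimality.
\end{description}

\section{Background}\label{sec:background}

\subsection{Learning Halfspaces with Noise}

Random classification noise was introduced by Angluin and Laird \cite{AL}. Bylander \cite{Bylander} learned halfspaces with a margin in this model. Blum, Frieze, Kannan, and Vempala \cite{BFKV} and Edith Cohen \cite{Cohen} removed the margin assumption. For Massart noise \cite{MN}, the first efficient distribution-free algorithm is due to Diakonikolas, Gouleakis, and Tzamos \cite{DGT}, and Chen, Koehler, Moitra, and Yau \cite{CKMY} gave a proper one. Their sample sizes depend on the bit length of the examples. Diakonikolas, Kane, and Tzamos removed this dependence \cite{DKT}, and later made the running time strongly polynomial \cite{DTK}. The sample sizes in all of these results for general halfspaces are superlinear polynomials in $d$.

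Error $\eta+\eps$ is the standard target for Massart noise, because there is strong evidence that efficient algorithms cannot in general compete with the error of $f$ itself \cite{NT,DKMR}. We follow \cite{BFKV,DGT} in building a decision list of classifiers that may abstain. Our potential function is a variant of the leaky ReLU loss of \cite{DGT}, and we update it with paired multiplicative weights as in \cite{KW}.

\subsection{Reweighting and Outlier Removal}

Earlier learners create a margin by removing outliers \cite{BFKV,DV} or by applying a Forster transform \cite{DKT,DTK}. The reweighting of \cite{CLMMPS} is a relative of both. We use it to bound the influence of individual labels. Hopkins, Kane, Lovett, and Mahajan \cite{HKLM} also achieve a nearly linear dependence on $d$ by making the cost of a round proportional to the fraction of points that it classifies. Their learner makes noiseless membership queries.

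\subsection{Reusing Data}

Our random choice of direction is the exponential mechanism of McSherry and Talwar \cite{MT}, which was used to select update directions in \cite{TTZ}. Charging each data point only for the steps that involve it goes back to private set cover \cite{GLMRT} and individual privacy accounting \cite{FZ}. That differential privacy allows adaptive reuse of a sample was shown in \cite{DFHPRR,BNSSSU}. Leave-one-out prediction is classical \cite{HLW}, and the pair of martingales that gives it a high probability guarantee comes from \cite{ACSZ}. We prove the versions of these tools that we need.

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{The Noise Model}

Examples $(\bv x,y)$ are drawn independently from a distribution $\mathcal D$, where $\bv x$ has rational coordinates and $y\in\{-1,1\}$. We call $\mathcal D$ \emph{$\eta$-Massart} if some halfspace $f$ satisfies $\Pr[y\ne f(\bv x)\mid\bv x]\le\eta$ for all $\bv x$. We take $\sign(0)=1$ and write
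\[
\beta=1-2\eta,\qquad \err(H)=\Pr_{\mathcal D}[H(\bv x)\ne y].
\]
We assume until Section \ref{sec:extensions} that $\eta$ is given.

\subsection{Partial Classifiers}

A \emph{partial classifier} is a randomized map from points to $\{-1,1,\bot\}$, where $\bot$ means that it abstains. Its \emph{coverage} is the probability that it does not abstain. The \emph{loss} of a prediction $\hat y$ on a label $y$ is
\[
\loss(\hat y,y)=\mathbf 1[\hat y=-y]-\eta\cdot\mathbf 1[\hat y\neq\bot].
\]
Losses lie in $[-\eta,1-\eta]$, an interval of length one. If $\hat y$ equals $1$ with probability $\pi^+$ and $-1$ with probability $\pi^-$, then
\begin{equation}\label{eq:loss}
\E\loss(\hat y,y)=\tfrac12\left(\beta(\pi^++\pi^-)-y(\pi^+-\pi^-)\right).
\end{equation}

\subsection{Samples as Matrices}

Given points $\bv x_1,\dots,\bv x_N$, we append a coordinate equal to $1$ to each and clear denominators. This gives the rows $\bv a_i$ of an integer matrix $\bv A$. From now on, $d\geq2$ denotes its number of columns. Let $f_i=f(\bv x_i)$, let $M$ be the largest absolute value of an entry of $\bv A$, and let $R=(dM)^{d+1}$.

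Increasing the threshold $\theta$ slightly makes the separation strict on a finite set. So there is a vector $\bv w$ with
\begin{equation}\label{eq:separator}
f_i\ip{\bv a_i}{\bv w}\ge1\ \text{ for all } i,\qquad \norm{\bv w}_2\le R .
\end{equation}
The norm bound follows by applying Cramer's rule to a minimal face of the feasible region. We fix such a $\bv w$ as a function of $\bv A$ and $f$. It appears only in the analysis.

\subsection{Parameters}\label{sec:params}

In Sections \ref{sec:directions} to \ref{sec:reuse}, we fix a rational accuracy $\eps\le\min\{1/200,\beta/8\}$ and a positive integer $\ell$, and set
\[
\beta'=\beta-8\eps,\quad B=\frac1\eps,\quad Q=\lceil64\ln(2B)\rceil+1,\quad
K=\left\lceil\frac{32\ell^2}{\eps^2}\right\rceil,\quad \lambda=\frac{\eps}{32\ell},\quad T=\left\lceil\frac{QN}{4K}\right\rceil .
\]
We assume that
\begin{equation}\label{eq:size}
N\ge8dKQ\qquad\text{and}\qquad \ell\ge8\ln N .
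\end{equation}
These conditions imply $N\ge\eps^{-2}$, $Q+1\le16\ell$, $T\le N$, $\eps K\ge6$, and $\lambda\eps K\ge\ell$.

\section{Update Directions via Coherence Reduction}\label{sec:directions}

In this section we construct, for any large set of rows, a short list of directions that can stand in for the unknown halfspace. Labels play no role. We begin with a terminating version of the whack-a-mole procedure of \cite{CLMMPS}. For a diagonal matrix $\bv W$, let
\[
\bv\Pi=\bv{WA}\left(\bv A^\top\bv W^2\bv A+\rho\bv I\right)^{-1}\bv A^\top\bv W,\qquad \rho=(NKR)^{-2}.
\]
The diagonal entries of $\bv\Pi$ are the leverage scores of $\bv{WA}$, up to the small ridge term $\rho$. We have $\bv 0\preceq\bv\Pi\preceq\bv I$ and $\tr\bv\Pi\le d$.

\begin{lemma}[Reweighting]\label{lem:reweight}
Let $I$ be a set of at least $4dK$ rows. In polynomial time we can find a diagonal $\bv W$, positive on $I$ and zero elsewhere, such that $\Pi_{ii}\le1/K$ for all $i$ and $W_{ii}=1$ for some $i$.
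\end{lemma}

\begin{proof}
Start with $W_{ii}=1$ for $i\in I$. While some $\Pi_{ii}$ exceeds $1/K$, halve $W_{ii}$. Each halving decreases $\bv A^\top\bv W^2\bv A$ in the semidefinite order. It therefore divides $\Pi_{ii}$ by at most $4$ and does not decrease any other diagonal entry. Hence every row that has ever been halved has $\Pi_{ii}>1/(4K)$. Since $\tr\bv\Pi\le d$, there are fewer than $4dK$ such rows, and some row of $I$ keeps weight $1$. Finally, $\Pi_{ii}\le W_{ii}^2\norm{\bv a_i}_2^2/\rho$, so row $i$ is halved $O(\log(K\norm{\bv a_i}_2^2/\rho))$ times.
\end{proof}

Our algorithm will need to keep two linear scores high at once. For this reason we include mixtures of two columns in the list.

\begin{lemma}[Small and Expressive Directions]\label{lem:directions}
Let $I$ be a set of at least $4dK$ rows. From $\bv A$ and $I$ we can compute, in polynomial time, a list $\mathcal C(I)$ of at most $N^4$ vectors $\bv h\in\R^N$, each supported on $I$ and satisfying
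\[
\norm{\bv h}_\infty\le1,\qquad\norm{\bv h}_2^2\le K .
\]
Furthermore, there is a vector $\bv v$ supported on $I$, determined by $\bv A$, $I$, and $f$, with two properties.
\begin{enumerate}[label=(\alph*)]
\item $f_iv_i\ge0$ for all $i$, $\norm{\bv v}_1=K$, and $\norm{\bv v}_\infty\le2$.
\item For any $\bv r,\bv r'\in[-2,2]^N$, some $\bv h\in\mathcal C(I)$ has both $\ip{\bv r}{\bv h}\ge\ip{\bv r}{\bv v}-6$ and $\ip{\bv r'}{\bv h}\ge\ip{\bv r'}{\bv v}-6$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\bv W$ from Lemma \ref{lem:reweight}, and call the columns of $\pm K\bv\Pi$ \emph{atoms}. Because $\bv 0\preceq\bv\Pi\preceq\bv I$,
\[
K|\Pi_{ij}|\le K\sqrt{\Pi_{ii}\Pi_{jj}}\le1,\qquad K^2(\bv\Pi^2)_{jj}\le K^2\Pi_{jj}\le K .
\]
So atoms satisfy both norm bounds, and so do their convex combinations. Let $\mathcal C(I)$ consist of all vectors $\alpha\bv g+(1-\alpha)\bv g'$, where $\bv g,\bv g'$ are atoms and $\alpha\in\{0,1/N,\dots,1\}$. There are at most $4N^2(N+1)\le N^4$ of them.

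Let $\bv z=\bv{WAw}$ and $\bv v=K\bv z/\norm{\bv z}_1$. By \eqref{eq:separator}, $f_iz_i\ge0$ for all $i$, and $\norm{\bv z}_1\ge1$ because some row has weight $1$. The vector
\[
\bv\Pi\bv v=\sum_j\frac{z_j}{\norm{\bv z}_1}\,K\bv\Pi\bv e_j
\]
is a convex combination of atoms. It is also close to $\bv v$. With $\bv X=\bv{WA}$, we have $\bv z-\bv\Pi\bv z=\rho\bv X(\bv X^\top\bv X+\rho\bv I)^{-1}\bv w$. Since $\rho\sigma/(\sigma^2+\rho)\le\sqrt\rho$ for all $\sigma\ge0$,
\[
\norm{\bv v-\bv\Pi\bv v}_2\le K\sqrt\rho\,R=1/N .
\]
Thus $\norm{\bv v-\bv\Pi\bv v}_1\le1$. In particular $\norm{\bv v}_\infty\le2$, which proves (a).

For (b), map each vector $\bv g$ to the point $(\ip{\bv r}{\bv g},\ip{\bv r'}{\bv g})$ in the plane. The image of $\bv\Pi\bv v$ lies in the polygon spanned by the images of the atoms. Move it in direction $(1,1)$ until it reaches the boundary. This gives a convex combination of two atoms that does at least as well as $\bv\Pi\bv v$ in both coordinates. Rounding its coefficient to a multiple of $1/N$ changes it by at most $2$ in $\ell_1$ norm. In total, each inner product loses at most $2(1+2)=6$.
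\end{proof}

\section{Classifying a Sample via Multiplicative Updates}\label{sec:fit}

We now give the procedure outlined in the introduction. Each row has two positive weights $p_i$ and $q_i$, which vote for the labels $1$ and $-1$. Their sum is the row's \emph{mass} $m_i$. We also record the sum $u_i$ and the sum of squares $s_i$ of the updates that the row has received. A row leaves the process when its mass reaches $B$ or when $s_i$ reaches $Q$. Each step works with rows of comparable mass. We allow the label $0$, which will mark a test point.

\begin{algorithm}[H]
\caption{\Fit}\label{alg:fit}
{\bf input}: $N\times d$ matrix $\bv A$, labels $\bv y\in\{-1,0,1\}^N$\\
{\bf output}: probabilities $(\pi_i^+,\pi_i^-)$ of predicting $1$ and $-1$ on each row
\begin{algorithmic}[1]
\STATE Set $p_i=q_i=1$ and $u_i=s_i=0$. Throughout, $m_i$ denotes $p_i+q_i$.
\FOR{$t=1$ to $T$}
\IF{at least $N/4$ rows have $m_i\ge B$}
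\RETURN $(\pi_i^+,\pi_i^-)=(p_i,q_i)/(2B)$ \label{ln:first}
\ENDIF
\STATE Call a row \emph{live} if $m_i<B$ and $s_i<Q$. Choose the power of two $\mu$ for which the set $I$ of live rows with $m_i\in(\mu/2,\mu]$ is largest, breaking ties by the smallest $\mu$.
\STATE Set $r_i=\left(y_im_i-\beta'(p_i-q_i)\right)/\mu$ for $i\in I$, and $r_i=0$ otherwise.
\STATE Draw $\bv h\in\mathcal C(I)$ with probability proportional to $e^{\lambda S(\bv h)}$, where
\[
S(\bv h)=\min\left\{\ip{\bv r}{\bv h},\ \ip{\bv y}{\bv h}-\beta'K\right\}.
\]
\STATE Update $p_i\gets p_i(1+h_i/8)$, $q_i\gets q_i(1-h_i/8)$, $u_i\gets u_i+h_i$, and $s_i\gets s_i+h_i^2$.
\ENDFOR
\RETURN $(\pi_i^+,\pi_i^-)=(1/2+2u_i/Q,\ 1/2-2u_i/Q)$ \label{ln:second}
\end{algorithmic}
\end{algorithm}

The \emph{transcript} of a run is its sequence of selected directions. Given $\bv A$, the transcript determines all weights, all sets $I$, and the output. The labels enter only through the selection probabilities. We first check that the procedure is well defined.

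\begin{lemma}[Invariants]\label{lem:invariants}
In every run of \Fit, we always have $s_i\le Q+1$, $m_i\le2B$, and $|u_i|\le Q/4$. Every set $I$ has at least $4dK$ rows. The output satisfies $\sum_i(\pi_i^++\pi_i^-)\ge N/8$.
\end{lemma}

\begin{proof}
We use induction on the steps. Only live rows change. A step adds at most $1$ to $s_i$ and multiplies $m_i$ by at most $9/8$, which gives the first two bounds. Since $\ln(1+x)\ge x-x^2$ for $|x|\le1/2$, we have $\ln p_i\ge u_i/8-s_i/64$ and $\ln q_i\ge-u_i/8-s_i/64$. Therefore
\begin{equation}\label{eq:mass}
\frac{|u_i|}8-\frac{Q+1}{64}\le\ln m_i\le\ln(2B)\le\frac{Q-1}{64}.
\end{equation}
This shows that $|u_i|\le Q/4$. It also shows that any two masses are within a factor $e^{Q/32}$ of each other, so they occupy at most $Q$ of the intervals $(\mu/2,\mu]$.

Before step $t$, we have $\sum_is_i\le(T-1)K<QN/4$, so fewer than $N/4$ rows have $s_i\ge Q$. If the procedure does not return, then fewer than $N/4$ rows have $m_i\ge B$. Hence more than $N/2$ rows are live, and $|I|\ge N/(2Q)\ge4dK$.

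Finally, the output of Line \ref{ln:first} has total coverage at least $(N/4)B/(2B)=N/8$, and the output of Line \ref{ln:second} has total coverage $N$.
\end{proof}

We call a run \emph{successful} if every selected direction has $S(\bv h)\ge0$. The two parts of the score correspond to the two ways in which \Fit{} can return.

\begin{lemma}[Successful Runs Have Low Loss]\label{lem:lowloss}
If $\bv y\in\{-1,1\}^N$ and the run is successful, then its predictions have expected loss at most $5\eps$, on average over the rows.
\end{lemma}

\begin{proof}
Consider the potential
\[
\Phi=\sum_i\left(y_i(p_i-q_i)-\beta'm_i\right).
\]
Initially $\Phi\ge-2N$. A step adds $h_im_i/8$ to $p_i-q_i$ and adds $h_i(p_i-q_i)/8$ to $m_i$. It therefore adds exactly $\mu\ip{\bv r}{\bv h}/8\ge0$ to $\Phi$. If we return at Line \ref{ln:first}, then
\[
\sum_i\left(y_i(\pi_i^+-\pi_i^-)-\beta'(\pi_i^++\pi_i^-)\right)=\frac{\Phi}{2B}\ge-\eps N .
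\]
If we return at Line \ref{ln:second}, then each of the $T$ steps has added at least $\beta'K$ to $\ip{\bv y}{\bv u}$. So
\[
\sum_i\left(y_i(\pi_i^+-\pi_i^-)-\beta'(\pi_i^++\pi_i^-)\right)=\frac4Q\ip{\bv y}{\bv u}-\beta'N\ge\frac{4T\beta'K}{Q}-\beta'N\ge0 .
\]
Replacing $\beta'$ by $\beta$ costs at most $8\eps N$ in either case. By \eqref{eq:loss}, the average loss is at most $9\eps/2$.
\end{proof}

\section{Reusing Labels via Stability}\label{sec:reuse}

It remains to show that runs on noisy labels are successful. Throughout this section, the points $\bv x_i$ are fixed and arbitrary. We say that $\bv y$ is a vector of \emph{Massart labels} if the variables $\xi_i=y_if_i\in\{-1,1\}$ are independent and $\eta_i=\Pr[\xi_i=-1]\le\eta$.

\begin{theorem}[Success on Noisy Labels]\label{thm:success}
On Massart labels, \Fit{} is successful with probability at least $1-2N^5e^{-\ell}$, over both the labels and its own choices.
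\end{theorem}

We need two lemmas. The first says that changing one label barely changes the distribution of the transcript. Its bound depends on the cap $Q$ and not on the number of steps. The proof is a supermartingale calculation, which we give in Appendix \ref{app:stability}.

\begin{lemma}[Stability]\label{lem:stability}
Let $\bv y,\bv y'\in\{-1,0,1\}^N$ differ in one entry, and let $G$ map transcripts to $[0,1]$. Then
\[
\E\nolimits_{\bv y}[G]\le e^{\eps}\,\E\nolimits_{\bv y'}[G]+e^{-\ell},
\]
where the subscript gives the labels supplied to \Fit. In particular, the two expectations differ by at most $2\eps$.
\end{lemma}

The second lemma says that the transcript cannot single out a set of unusually noisy rows, even if the set has only about $K$ elements.

\begin{lemma}[Noise Under Adaptive Weights]\label{lem:noise}
Run \Fit{} on Massart labels. Let $\bv c$ be a function of the transcript that is either zero or a probability vector with entries at most $4/K$. Then
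\[
\Pr\Big[\sum_ic_i\xi_i<(\beta-4\eps)\sum_ic_i\Big]\le3N^2e^{-\ell}.
\]
\end{lemma}

\begin{proof}
Define
\[
D=\sum_ic_i(\beta-3\eps-\xi_i),\qquad \omega=\eps K/8,\qquad g=\min\{e^{\omega D},e^\ell\}.
\]
We will bound $\E[Dg]$ one row at a time. Let $X_i^+$ and $X_i^-$ be the values of $\E[c_ig]$ when $\xi_i$ is set to $1$ and to $-1$, and the other labels are random.

For a fixed transcript, flipping $\xi_i$ changes $D$ by at most $8/K$, and so changes $g$ by a factor of at most $e^\eps$. For fixed other labels, Lemma \ref{lem:stability} applies to the function $c_ig/e^\ell$ evaluated at $\xi_i=1$. Together these give
\[
X_i^-\le e^\eps\left(e^\eps X_i^++1\right)\le e^{2\eps}X_i^++2 .
\]
Using $1+\beta=2(1-\eta)$ and $1-\beta=2\eta$, we obtain
\begin{align*}
\E[c_i(\beta-3\eps-\xi_i)g]&=\eta_i(1+\beta-3\eps)X_i^--(1-\eta_i)(1-\beta+3\eps)X_i^+\\
&\le2\eta(1-\eta)X_i^--\left(2\eta(1-\eta)+\tfrac32\eps\right)X_i^+\\
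&\le\tfrac12\left(e^{2\eps}-1-3\eps\right)X_i^++1\le1 .
\end{align*}
Summing over $i$ gives $\E[Dg]\le N$.

On the other hand, $Dg\ge-1/\omega$ always, and $Dg\ge(\ell/\omega)e^\ell$ whenever $D\ge\ell/\omega$. Hence
\[
\Pr[D\ge\ell/\omega]\le(N\omega+1)e^{-\ell}/\ell\le3N^2e^{-\ell}.
\]
The event in the lemma implies $D>\eps$, and $\eps\ge\ell/\omega$ by the choice of $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:success}]
Fix a step $t$, and let $\bv v$ be the vector from Lemma \ref{lem:directions} for the set $I$ of that step. Both $\bv v$ and the current masses are functions of the transcript. Apply Lemma \ref{lem:noise} twice, with $c_i$ proportional to $|v_i|$ and with $c_i$ proportional to $m_i|v_i|$. If the run ends before step $t$, take $\bv c=\bv 0$. Masses in $I$ are within a factor $2$ of each other, so both choices satisfy $c_i\le4/K$. Since $y_iv_i=\xi_i|v_i|$, with probability at least $1-6N^2e^{-\ell}$ we have
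\[
\ip{\bv y}{\bv v}\ge(\beta-4\eps)K,\qquad\sum_iy_im_iv_i\ge(\beta-4\eps)\sum_im_i|v_i| .
\]
In that case $\ip{\bv y}{\bv v}-\beta'K\ge4\eps K$. Also, because $|p_i-q_i|\le m_i$ and $\beta'\ge0$,
\[
\ip{\bv r}{\bv v}\ge\frac{\beta-4\eps-\beta'}{\mu}\sum_im_i|v_i|\ge2\eps K .
\]
The entries of $\bv r$ and $\bv y$ lie in $[-2,2]$. By Lemma \ref{lem:directions}(b), some direction has score at least $2\eps K-6\ge\eps K$. The probability of selecting a direction with negative score is then at most $N^4e^{-\lambda\eps K}\le N^4e^{-\ell}$.

So each step fails with probability at most $(6N^2+N^4)e^{-\ell}\le2N^4e^{-\ell}$, and there are $T\le N$ steps.
\end{proof}

\section{Generalization via Adding One Row}\label{sec:generalize}

We now turn \Fit{} into a classifier for new points.

\begin{theorem}[Partial Learning]\label{thm:partial}
Let $\eps,\delta\in(0,1)$ and let $\mathcal D$ be $\eta$-Massart. From $O(d\eps^{-2}\log^3(d/\eps\delta))$ examples we can construct a partial classifier that runs in polynomial time and, with probability at least $1-\delta$, has coverage at least $1/10$ and expected loss at most $\eps$ under $\mathcal D$.
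\end{theorem}

\begin{proof}
It suffices to obtain loss $11\eps$ when $\eps\le1/200$. If $\beta<8\eps$, a uniformly random guess has coverage $1$ and loss $\beta/2<4\eps$. So assume $\beta\ge8\eps$ and use the parameters of Section \ref{sec:params}. Let $n=8dKQ$. We can choose $\ell=O(\log(d/\eps\delta))$ so that $e^\ell\ge(2n)^8/\delta$. Then \eqref{eq:size} holds for every $N\in(n,2n]$.

Draw examples $z_1,\dots,z_{2n}$. For $N\in(n,2n]$, define a partial classifier $H_N$ as follows. Given $\bv x$, add $(\bv x,0)$ to $z_1,\dots,z_{N-1}$, put these $N$ rows in random order, run \Fit, and predict according to its output on the row of $\bv x$. Our classifier picks $N$ uniformly at random and applies $H_N$.

\emph{Leave-one-out error.} Let $Z$ be a multiset of $N$ labeled examples, and let $\phi(Z)$ be the probability that \Fit{} is unsuccessful on a random ordering of $Z$. Hold out a uniformly random element of $Z$ and predict its label from the others by the rule above. This is a run of \Fit{} on $Z$ with one label replaced by $0$. By Lemma \ref{lem:stability}, restoring that label changes the expected loss and the coverage by at most $2\eps$. So by Lemmas \ref{lem:invariants} and \ref{lem:lowloss}, the held-out prediction has
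\begin{equation}\label{eq:loo}
\text{coverage at least }1/8-2\eps\qquad\text{and}\qquad\text{expected loss at most }7\eps+\phi(Z).
\end{equation}
Let $Z_N=\{z_1,\dots,z_N\}$. Conditioned on the points, its labels are Massart labels, so Theorem \ref{thm:success} gives $\E\phi(Z_N)\le2N^5e^{-\ell}$. By Markov's inequality and a union bound, $\phi(Z_N)\le\eps$ for all $N\in(n,2n]$, except with probability $(2n)^7e^{-\ell}\le\delta/2$.

\emph{Two martingales.} Let $Y_N$ be the loss of $H_N$ on $z_N$, averaged over the internal randomness of $H_N$. Conditioned on $z_1,\dots,z_{N-1}$, the mean of $Y_N$ is the expected loss of $H_N$ under $\mathcal D$.

We can also reveal the sample backwards. Let $\mathcal G_N$ be generated by the multiset $Z_N$ and by $z_{N+1},\dots,z_{2n}$. These $\sigma$-algebras grow as $N$ decreases. Since $H_N$ ignores the order of its training examples, $Y_N$ is $\mathcal G_{N-1}$-measurable. Given $\mathcal G_N$, the example $z_N$ is a uniformly random element of $Z_N$. So $\E[Y_N\mid\mathcal G_N]$ is the leave-one-out loss in \eqref{eq:loo}.

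All $Y_N$ lie in an interval of length one. Apply the Azuma--Hoeffding inequality to both martingales. Except with probability $2e^{-2n\eps^2}$, the average loss of the $H_N$ under $\mathcal D$ exceeds the average leave-one-out loss by at most $2\eps$. The same argument applies to the probability of abstaining. Since $4e^{-2n\eps^2}\le\delta/2$, with probability $1-\delta$ our classifier has loss at most $10\eps$ and coverage at least $1/8-4\eps$.

\emph{Precision.} An evaluation makes $O(n)$ random choices, each among at most $(2n)^4$ options. Computing their probabilities to $O(\log n)$ bits changes the distribution of the prediction by at most $\eps$ in total variation. The evaluation then uses $O(n\log n)$ random bits. All directions have polynomial bit length, and each weight is a product of at most $T$ factors, so the other calculations can be done exactly in polynomial time. The resulting loss is at most $11\eps$ and the coverage is at least $1/8-5\eps\ge1/10$.
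\end{proof}

\section{The Learning Algorithm}\label{sec:algo}

\subsection{Algorithm Description}

We apply Theorem \ref{thm:partial} repeatedly to the part of the distribution on which all earlier classifiers abstain. Examples from this part become rarer in later rounds, but we can also afford to be less accurate on it.

Let $\nu_k=0.9^k$, and let $k^*=O(\log(1/\eps))$ be the first index with $\nu_{k^*}\le\eps$. For $k<k^*$, set $\eps_k=\eps\nu_k^{-2/3}<1$. Let $n_k$ be the sample bound of Theorem \ref{thm:partial} for accuracy $\eps_k$ and failure probability $\delta/(4k^*)$. We may assume that $n_k\ge4\ln(4k^*/\delta)$.

\begin{algorithm}[H]
\caption{\textsc{Learn}}\label{alg:learn}
{\bf input}: access to examples from $\mathcal D$, parameters $\eta,\eps,\delta$\\
{\bf output}: a randomized classifier
\begin{algorithmic}[1]
\STATE Start with an empty list of partial classifiers.
\FOR{$k=0$ to $k^*-1$}
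\STATE Draw $\lceil2n_k/\nu_{k+1}\rceil$ new examples. Keep those on which the whole list abstains.
\STATE If at least $n_k$ remain, apply Theorem \ref{thm:partial} to the first $n_k$ and append the result to the list.
\ENDFOR
\RETURN the classifier that follows the first member of the list that does not abstain, and predicts $1$ if there is none
\end{algorithmic}
\end{algorithm}

\subsection{Error and Sample Size Analysis}

\begin{fullmain}
Let $\eps,\delta\in(0,1/2]$, and let $\mathcal D$ be an $\eta$-Massart distribution whose points have rational coordinates of bit length at most $b$. There is an algorithm that draws $O(d\eps^{-2}\log^3(d/\eps\delta))$ examples and, with probability at least $1-\delta$, outputs a deterministic classifier $H$ with $\err(H)\le\eta+\eps$. Both learning and evaluating $H$ take time polynomial in $d$, $b$, $1/\eps$, and $\log(1/\delta)$.
\end{fullmain}

\begin{proof}
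We obtain error $\eta+O(\eps)$, which suffices after rescaling $\eps$. Let $\mu_k$ be the probability that the list abstains at the start of round $k$. Abstention depends only on $\bv x$ and on independent random bits. Hence $\mathcal D$ conditioned on abstention is again $\eta$-Massart, and the examples that we keep are independent draws from it.

If $\mu_k\ge\nu_{k+1}$, a Chernoff bound shows that at least $n_k$ examples remain, except with probability $e^{-n_k/4}\le\delta/(4k^*)$. So with probability $1-\delta/2$, we skip only rounds with $\mu_k<\nu_{k+1}$, and every call to Theorem \ref{thm:partial} succeeds. By induction, $\mu_k\le\nu_k$ for all $k$.

The classifier added in round $k$ errs with probability at most $\eta(\mu_k-\mu_{k+1})+\mu_k\eps_k$, by the definition of loss. The error of the output is therefore at most
\[
\eta+\sum_{k<k^*}\nu_k\eps_k+\nu_{k^*}\le\eta+\eps\sum_{k\geq0}\nu_k^{1/3}+\eps\le\eta+31\eps .
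\]
The number of examples drawn is
\[
O\Big(\sum_{k<k^*}\frac{n_k}{\nu_k}\Big)=O\Big(\frac d{\eps^2}\log^3\frac d{\eps\delta}\cdot\sum_{k\geq0}\nu_k^{1/3}\Big)=O\Big(\frac d{\eps^2}\log^3\frac d{\eps\delta}\Big).
\]
Evaluating the list takes at most $k^*$ runs of \Fit, so the time bounds follow from Theorem \ref{thm:partial}.

Finally, we fix the random bits of the classifier. By Markov's inequality, a random choice of bits gives error at most $\eta+32\eps$ with probability at least $\eps/(\eta+32\eps)=\Omega(\eps)$. Try $O(\eps^{-1}\log(1/\delta))$ choices, and return the one that does best on $O(\eps^{-2}\log(1/\eps\delta))$ new examples. By Hoeffding's inequality, its error is at most $\eta+34\eps$, except with additional probability $\delta/2$.
\end{proof}

\subsection{Extensions and Optimality}\label{sec:extensions}

\paragraph{Unknown noise rate.} The time and sample bounds hold whether or not the supplied value of $\eta$ is valid. We can therefore run the algorithm on the same examples for every multiple of $\eps$ below $1/2$, add the two constant classifiers, and select by validation. This gives error $\eta+O(\eps)$ without knowledge of $\eta$.

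\paragraph{Other classes and noise models.} Under random classification noise, the best possible error is exactly $\eta$, so Theorem \ref{thm:main} gives excess error $\eps$. Passing to monomial features gives the same guarantees for polynomial threshold functions of degree $k$, with $d$ replaced by $\binom{d+k}{k}$.

\paragraph{Lower bounds.} The standard argument shows that $\Omega(d/\eps^2)$ examples are necessary in the worst case over $\eta$. Take the uniform distribution on $d$ shattered points, a uniformly random labeling $f$, and random classification noise with $\eta=1/2-2\eps$. A classifier with error $\eta+\eps$ must agree with $f$ on three quarters of the points. But changing one value of $f$ changes the distribution of $n$ examples by $O(n\eps^2/d)$ in relative entropy. If $n\le cd/\eps^2$ for a small constant $c$, Pinsker's inequality shows that each value is guessed incorrectly with probability at least $0.45$. This rules out success probability $0.9$.

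For a fixed $\eta<1/2$, inefficient algorithms need only $\tilde O(d/\eps)$ examples \cite{MN}. There is evidence that efficient algorithms cannot match this when $\eps$ is small: statistical query algorithms and low-degree tests need on the order of $\sqrt d/\eps^2$ examples, even for Gaussian data \cite{DDKWZ}. We do not know whether $\tilde O(d/\eps+\sqrt d/\eps^2)$ examples suffice for fixed $\eta$, or whether the bound of Theorem \ref{thm:main} can be achieved by a proper learner.

\appendix
\section{Stability of the Transcript}\label{app:stability}

\begin{proof}[Proof of Lemma \ref{lem:stability}]
Suppose that $\bv y$ and $\bv y'$ differ in entry $i$. Fix the directions selected before some step. The list $\mathcal C(I)$ for this step is then the same under both label vectors. Let $S,S'$ be the two score functions and let $P,P'$ be the two selection distributions. Write
\[
\Delta(\bv h)=\lambda\left(S(\bv h)-S'(\bv h)\right).
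\]
Changing the label changes $y_i$ and $r_i$ by at most $2$, so $|\Delta(\bv h)|\le2\lambda|h_i|$. The log-likelihood ratio of the selected direction is
\[
L(\bv h)=\ln\frac{P(\bv h)}{P'(\bv h)}=\Delta(\bv h)+\ln\E\nolimits_P\left[e^{-\Delta}\right].
\]

Let $\kappa=2\ell/\eps\ge1$ and $X=\kappa\Delta$. Then $\kappa\lambda=1/16$, so $|X|\le|h_i|/8\le1/8$. We use $e^x\le1+x+x^2$ for $|x|\le1$ twice. First, by Jensen's inequality,
\[
\left(\E\nolimits_Pe^{-\Delta}\right)^\kappa\le\E\nolimits_Pe^{-X}\le\exp\left(-\E\nolimits_PX+\E\nolimits_PX^2\right).
\]
Second, since $(X-4X^2)^2\le\frac94X^2$,
\[
\E\nolimits_Pe^{X-4X^2}\le1+\E\nolimits_PX-\E\nolimits_PX^2\le\exp\left(\E\nolimits_PX-\E\nolimits_PX^2\right).
\]
Multiplying these bounds gives $\E_P\exp(\kappa L-4X^2)\le1$.

Now let $L_t$ and $X_t$ be the values at step $t$ of a run on $\bv y$, and set both to zero after the run ends. By the last inequality, $\exp(\sum_t(\kappa L_t-4X_t^2))$ has expectation at most $1$. By Lemma \ref{lem:invariants}, every run satisfies
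\[
4\sum_tX_t^2\le\frac{s_i}{16}\le\frac{Q+1}{16}\le\ell .
\]
Markov's inequality gives
\[
\Pr\Big[\sum_tL_t>\eps\Big]\le e^{\ell-\kappa\eps}=e^{-\ell}.
\]
Every transcript outside this event is at most $e^\eps$ times as likely under $\bv y$ as under $\bv y'$. This proves the first claim. The second follows by symmetry, since $e^\eps-1+e^{-\ell}\le2\eps$.
\end{proof}

\end{document}
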